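\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\lt}{\mathrm{L}}
\newcommand{\rt}{\mathrm{R}}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title{Mass Generation at All Temperatures for Classical and Quantum
Planar Lattice Systems with Non-Abelian Symmetry}
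\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider classical and quantum lattice systems on $\ZZ^2$ with an arbitrary
smooth, bounded, finite range interaction which is invariant under a compact
connected semisimple Lie group. We prove that, at every positive temperature and
in every equilibrium state, all local observables with no invariant component
have exponentially decaying correlations. Thus Polyakov's prediction of mass
generation follows from symmetry and locality alone: no sign condition,
correlation inequality, reflection positivity or translation invariance is needed.
The result covers frustrated and disordered quantum magnets, the Hubbard model at
any coupling and filling, and the projective and principal chiral models. The
logarithm of the correlation length is bounded by a polynomial in the inverse
temperature. For the Berezin quantization of an $\mathbb{S}^2$-valued system, one
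bound holds for all values of the spin and for the classical limit.
\end{abstract}

\tableofcontents

\section{Introduction}

Equilibrium states of an infinite lattice system are selected by the
Kubo--Martin--Schwinger (KMS) condition in the quantum case \cite{BR} and by the
Dobrushin--Lanford--Ruelle (DLR) equations in the classical case. For
$\mathbb{S}^2$-valued spins the latter amount to a classical KMS condition
\cite{DV}. In order to compare classical and quantum phase transitions, Drago,
Pettinari and van de Ven \cite{DPV} placed the two theories in a single family,
indexed by the spin $j\in\ZZ_+/2\cup\{\infty\}$. They proved that all members of
the family have a unique KMS state above a common temperature, see also
\cite{DPV2}. Here we look for a common property which holds at \emph{all} positive
temperatures.

In two dimensions the basic statement of this kind is the \textbf{Mermin--Wagner
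theorem}: continuous symmetries are not broken \cite{MW,DS,FP}. Its quantitative
versions bound correlations by an inverse power of the distance
\cite{MS,KT,BFU}. These results apply to very general interactions, but they use
only a one-parameter subgroup of the symmetry group, and for $U(1)$ a power law is
the truth \cite{FS}. Polyakov \cite{Po} predicted that a non-abelian symmetry leads
instead to \textbf{mass generation}, that is, to exponential decay at every
positive temperature. The same is expected for quantum systems \cite{CHN,BFU}. The
phenomenon is delicate, since an arbitrarily small anisotropy restores a power law
at low temperature \cite{GdM}.

We prove this prediction for general finite range interactions. Our results are
the following.
\begin{enumerate}[(I)]
\item Let the interaction be invariant under a compact connected semisimple Lie
group $G$. Theorem \ref{thm:main} implies that every classical or quantum
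equilibrium state $\omega$ satisfies
\[
|\omega(\mathfrak{a}\mathfrak{b})|\le
C|X|\,e^{-\dist(X,Y)/\xi}\|\mathfrak{a}\|\|\mathfrak{b}\|\,,
\qquad \log\xi\le C(1+\beta)^{24}\,,
\]
whenever $\mathfrak{a},\mathfrak{b}$ are localized in $X,Y$ and the $G$-average of
$\mathfrak{a}$ vanishes. The estimate is uniform in the boundary condition and, in
the setting of \cite{DPV}, in the spin $j$.

\item The first ingredient is the absence of equilibrium currents. We couple the
system to a connection which varies on a large scale $L$. Theorem \ref{thm:block}
shows that the response to any change of the connection inside one block of size
$L$ is small.

\item The second ingredient is that this smallness is multiplicative. By Theorem
\ref{thm:many}, the joint response of $k$ disjoint blocks is at most
$\varepsilon^k$. This holds also for quantum KMS states, where one cannot
condition on the exterior of a block.
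\end{enumerate}

The closest earlier result is OpenAI's proof \cite{OAI} of exponential decay for
the classical ferromagnetic nearest neighbour $O(n)$ model, $n\ge3$; see also Ding,
Huang and Yang \cite{DHY}. We borrow a central idea of \cite{OAI}: rotations about
two axes, summed over many scales, produce a twist about the third axis, and the
positivity of a square then bounds the response to this twist from one side.
Proposition \ref{prop:convex} is a non-commutative version of that estimate in a
background connection. To reach exponential decay, \cite{OAI} uses correlation
inequalities for sign clusters, which are specific to the model. For the classical
$\RR P^2$ model, Oshikawa \cite{Os} obtained decay faster than any power. For
general quantum systems at low temperature, the best published bounds that we know
are the power laws of \cite{KT,BFU}. Our replacement for the correlation
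inequalities consists of the two-sided estimate (II), the product estimate (III)
and an expansion in a coarse $\ZZ_4$ gauge field. Local Ward identities were used
for the decay of correlations already in \cite{AS}, and our quantum currents are
built by Hastings' quantum belief propagation \cite{Ha}.

\bigskip

Section \ref{sec:setting} introduces the systems, states the main theorem and
describes the coupling to a connection. Section \ref{sec:block} treats a single
block, by an argument which is common to the classical and the quantum case.
Section \ref{sec:many} deals with many blocks, and Section \ref{sec:decay}
completes the proof of the main theorem.

\section{Lattice systems with a non-abelian symmetry}
\label{sec:setting}

In Section \ref{sub:systems} we fix the setting and state the main result. Section
\ref{sub:connection} introduces the perturbed states on which its proof is based.

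\subsection{Classical and quantum systems on $\Gamma=\ZZ^2$}
\label{sub:systems}

Distances in $\RR^2\supset\Gamma:=\ZZ^2$ are measured in the sup norm. We fix a
range $r\ge1$ and set $B_z:=z+[-r,r]^2$. Let $G$ be a compact connected semisimple
Lie group, with an invariant norm on its Lie algebra.

A \textbf{classical system} is given by a compact manifold $M$ with a smooth
$G$-action and an invariant probability measure $\nu$. For $X\Subset\Gamma$ we set
$\fA_X:=C(M^X)$. A map $g\colon\Gamma\to G$ acts by
$(\alpha_gO)(\sigma):=O\big((g(x)^{-1}\sigma_x)_x\big)$.

A \textbf{quantum system} is given by an increasing family
$\{\fA_X\}_{X\Subset\Gamma}$ of finite dimensional $C^*$-algebras with a common
unit, such that $\fA_X$ and $\fA_Y$ commute when $X\cap Y=\varnothing$, together
with continuous unitary representations $U_x\colon G\to\fA_{\{x\}}$. Here
$\alpha_g$ is conjugation by $\prod_xU_x(g(x))$. This includes spin systems and
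the even observables of lattice fermions.

In both cases we write $\fA_X:=\fA_{X\cap\Gamma}$ for bounded $X\subset\RR^2$. An
observable is \textbf{invariant} if it is fixed by $\alpha_g$ for all constant $g$.
For $h\in G$ we denote by $\alpha_h^X$ the automorphism $\alpha_g$ with $g=h$ on
$X$ and $g=1$ elsewhere.

A \textbf{potential} is a family of self-adjoint $\Phi_z\in\fA_{B_z}$,
$z\in\Gamma$, smooth in the classical case. The formal sum $H:=\sum_z\Phi_z$ will
only occur in expressions to which finitely many terms contribute. We assume that,
for some $\kappa\ge1$,
\begin{equation}\label{eq:kappa}
\|\partial_1\cdots\partial_m\Phi_z\|\le\kappa\qquad(z\in\Gamma,\ 0\le m\le4)\,,
\end{equation}
whenever each $\partial_i$ generates the rotations of a single site along a unit
vector of the Lie algebra. The inverse temperature $\beta$ is absorbed in the
potential, so that $\kappa=O(1+\beta)$ for a given model. An \textbf{equilibrium
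state} is a DLR measure for $H$ and $\nu$ in the classical case. In the quantum
case it is a KMS state, at inverse temperature $1$, for the dynamics generated by
$i[H,\cdot\,]$.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $G$ and $r$, such that the following
holds with $\xi:=\exp(C\kappa^{24})$. Consider a classical or quantum system whose
potential fulfils \eqref{eq:kappa}. Let $X,Y\Subset\Gamma$ with
$\dist(X,Y)\ge R>0$, and assume that $\Phi_z$ is invariant whenever
$\dist(z,X)<R$. Then every equilibrium state $\omega$ satisfies
\begin{equation}\label{eq:main}
\big|\omega(\alpha_h^XO)-\omega(O)\big|\le C|X|\,e^{-R/\xi}\,\|O\|
\qquad\forall O\in\fA_{X\cup Y}\,,\ h\in G\,.
\end{equation}
\end{theorem}

Statement (I) follows by taking $O=\mathfrak{a}\mathfrak{b}$ and integrating over
$h$. Since no symmetry is required far from $X$, the theorem includes finite volume
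Gibbs states with arbitrary boundary terms obeying \eqref{eq:kappa}.

\begin{example}\label{ex:models}
\leavevmode
\begin{enumerate}[(i)]
\item Let $\varphi_z$ be smooth rotation invariant functions of the
$\mathbb{S}^2$-valued spins in $B_z$, bounded in $C^4$ uniformly in $z$. The Berezin
quantization map $Q_j$ is a contraction which intertwines the rotations of each site
\cite[\S2]{DPV}. Hence $\beta\varphi_z$ and all the potentials
$\beta Q_j(\varphi_z)$ fulfil \eqref{eq:kappa} with the same $\kappa$, and
\eqref{eq:main} holds with the same $\xi$ for all $j\in\ZZ_+/2\cup\{\infty\}$.
Competing, random, biquadratic and ring exchange couplings are allowed. So are the
triangular and kagome lattices, which embed in $\Gamma$ with finite range bonds.

\item The Hubbard model with finite range hopping is invariant under spin
rotations, for any coupling and chemical potential. Thus spin correlations and
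triplet pair correlations decay exponentially at every positive temperature. So
does $\omega(c^*_{x,\sigma}c_{y,\sigma'})$, as one sees by taking $X=\{x\}$ and
$h=-1\in SU(2)$. For real bipartite hopping at the particle-hole symmetric point,
the second $SU(2)$ symmetry \cite{YZ} gives the same conclusion for the on-site
pair and charge density correlations.

\item In the classical case one may take $M=\mathbb{S}^{n-1}$ or $\RR P^{n-1}$ with
$n\ge3$, or $M=\mathbb{C}P^{n-1}$ or $SU(n)$ with $n\ge2$, and any smooth invariant
finite range action.
\end{enumerate}
\end{example}

\begin{remark}
Semisimplicity cannot be dropped. Any other compact connected Lie group has $U(1)$
as a quotient, so it acts on the plane rotator model, for which \eqref{eq:main}
fails \cite{FS}. Nor can there be a general decay statement for invariant
observables, because the models of Example \ref{ex:models}(i) may have first order
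transitions \cite{vES}. The exponent $24$ is an artefact of the proof; the expected
value is $1$.
\end{remark}

\subsection{Coupling to a connection}
\label{sub:connection}

The group $G$ is generated by the images of finitely many homomorphisms
$SU(2)\to G$, one for each root. By Baire's theorem and compactness, every $h\in G$
is a product of boundedly many elements of these images. Moreover, every element of
$SU(2)$ is a product of two elements of order four. Since $\alpha_h^X$ is an
isometry of $\fA_{X\cup Y}$, the estimate \eqref{eq:main} adds up along products.
We may therefore assume from now on that
\[
G=SU(2)\,,\qquad h=\exp(\pi T_3)\,,\qquad h^4=1\,,
\]
where $T_1,T_2,T_3$ is an orthonormal basis of $\mathfrak{g}=\mathfrak{su}(2)$ with
$[T_{a+1},T_{a+2}]=T_a$, indices being taken modulo $3$.

By a \textbf{form} we mean a smooth compactly supported $\mathfrak{g}$-valued
$1$-form on $\RR^2$, and we set $|v|_z:=\sup_{B_z}|v|$. We regard a form $A$ as a
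connection, with
\[
d_Af:=df+[A,f]\,,\qquad g\cdot A:=gAg^{-1}-dg\,g^{-1}
\]
for smooth $f\colon\RR^2\to\mathfrak{g}$ and $g\colon\RR^2\to G$. The derivative of
$e^{tf}\cdot A$ at $t=0$ is $-d_Af$. Let $\mathsf{P}_z^A(x)\in G$ be the parallel
transport along the segment from $z$ to $x$, so that
$\mathsf{P}_z^{g\cdot A}(x)=g(x)\mathsf{P}_z^A(x)g(z)^{-1}$. We set
\[
\Phi_z(A):=\alpha_{\mathsf{P}_z^A}(\Phi_z)\,,\qquad H(A):=\sum_z\Phi_z(A)\,.
\]
A smooth map $g$ is \textbf{admissible} if it equals $1$ outside a compact set and
at every $z\in\Gamma$ for which $\Phi_z$ is not invariant. For such $g$,
\begin{equation}\label{eq:cov}
\Phi_z(g\cdot A)=\alpha_g\big(\Phi_z(A)\big)\,.
\end{equation}
Let $\partial_v$ be the derivative with respect to $A$ in the direction $v$. The
transport for $A+v$ is the transport for $A$ times the ordered exponential of a
rotated copy of $-v$. Hence \eqref{eq:kappa} gives, uniformly in $A$,
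\begin{equation}\label{eq:deriv}
\|\partial_{v_1}\cdots\partial_{v_m}\Phi_z(A)\|\le C\kappa\prod_{i=1}^m|v_i|_z
\qquad(0\le m\le4)\,.
\end{equation}

Given an equilibrium state $\omega$, we denote by $\omega_A$ its \emph{unnormalized}
perturbation by the local observable $V=H(A)-H$. It satisfies
\begin{equation}\label{eq:statecov}
\omega_{g\cdot A}(\alpha_gO)=\omega_A(O)\qquad\text{for admissible }g\,.
\end{equation}
In the classical case $\omega_A(O):=\omega(Oe^{-V})$. This is a multiple of a DLR
measure for $H(A)$, and \eqref{eq:statecov} is a change of variables in the DLR
equations. The quantum case is covered by the next remark.

\begin{remark}\label{rmk:araki}
We work in the GNS representation of $\omega$. The vector $\Omega$ is cyclic and
separating for the generated von Neumann algebra; let $\Delta,J$ be its modular
operator and conjugation. We write $O^\lt$, or just $O$, for the operator
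representing $O$, and $O^\rt:=JO^*J$. We use the following results of Araki
\cite{Ar}, see also \cite[\S5.4.1]{BR} and \cite[\S5]{DJP}.
\begin{enumerate}[(i)]
\item The vector $\Delta^{\zeta_1}O_1\cdots\Delta^{\zeta_n}O_n\Omega$ is defined and
continuous on the tube $\operatorname{Re}\zeta_i\ge0$,
$\sum_i\operatorname{Re}\zeta_i\le\frac12$. It is holomorphic in the interior, and
its norm is at most $\|\Omega\|\prod_i\|O_i\|$.

\item For a local self-adjoint $V$ the vector
\[
\Omega_V:=\sum_{n\ge0}(-1)^n\int_{0\le s_1\le\dots\le s_n\le1/2}
\Delta^{s_1}V\Delta^{s_2-s_1}V\cdots\Delta^{s_n-s_{n-1}}V\Omega\,ds
\]
is cyclic and separating, has the same conjugation $J$, and defines a KMS
functional for $H+V$. Moreover $(\Omega_V)_{V'}=\Omega_{V+V'}$.
\end{enumerate}
We set $\Omega_A:=\Omega_{H(A)-H}$ and $\omega_A(O):=(\Omega_A,O\Omega_A)$.

Let $O_1,\dots,O_k$ be localized in disjoint regions. For
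$0\le s_1\le\dots\le s_k\le\frac12$ define
\[
\Xi(O_1,s_1;\dots;O_k,s_k):=
\Delta^{s_1}O_1\Delta^{s_2-s_1}O_2\cdots\Delta^{s_k-s_{k-1}}O_k\Omega\,,
\]
and extend $\Xi$ symmetrically in the pairs $(O_i,s_i)$. Since the $O_i$ commute,
$\Xi$ is continuous on $[0,\frac12]^k$. Away from coinciding times, $\partial_{s_i}$
replaces $O_i$ by $-[H,O_i]$. An insertion at $s_i=0$ can be pulled out as
$O_i^\lt$, and one at $s_i=\frac12$ as $O_i^\rt$. Indeed, when the free variables
are imaginary these rules follow from the fact that $\Delta^{-it}$ implements the
dynamics and from $\Delta^{1/2}O\Omega=O^\rt\Omega$, and they extend analytically by
(i). Consequently
\begin{equation}\label{eq:path}
\big(P_{1/2}^\rt-P_0^\lt\big)\,\Xi(\cdots)
=\int_0^{1/2}\Xi\big(\dot P_s-[H,P_s],s;\cdots\big)\,ds
\end{equation}
for every $C^1$ path such that $P_s$ and $[H,P_s]$ are localized in a finite region
which avoids the other insertions, indicated by the dots. By (ii), the same holds
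with $\Omega_V$ and $H+V$ in place of $\Omega$ and $H$.

To prove \eqref{eq:statecov}, write $\prod_xU_x(g(x))=e^{q}$ with $q=-q^*$ local.
Let $\Omega_t$ be the perturbed vector for $H_t:=e^{tq}H(A)e^{-tq}$. By (ii) and by
\eqref{eq:path} with $P_s=q$,
\[
\dot\Omega_t=-\int_0^{1/2}\Xi([q,H_t],s)\,ds=(q^\lt-q^\rt)\Omega_t\,.
\]
Together with \eqref{eq:cov} this gives
$\Omega_{g\cdot A}=(e^q)^\lt(e^{-q})^\rt\Omega_A$, hence \eqref{eq:statecov}.
\end{remark}

\section{Absence of equilibrium currents in a single block}
\label{sec:block}

This section proves Theorem \ref{thm:block}. Its proof uses only four properties of
the currents, which we list in Section \ref{sub:current} and verify in Section
\ref{sec:many}.

\subsection{Current systems}
\label{sub:current}

For a large integer $N$ we set
\[
D:=2^N\,,\qquad L:=2^{N^3}\,,\qquad \square_\rho:=[-\rho L,\rho L]^2\,.
\]
A form $v$ is \textbf{$(K,m)$-regular} if its derivatives of order $n$ are bounded
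by $KL^{-1-n}$ for $0\le n\le m$. We fix a $(K,2)$-regular connection $A$.
\textbf{Test functions} and \textbf{test forms} are smooth, $\mathfrak{g}$-valued and
supported in $\square_3$. From now on $C$ denotes constants which depend only on $r$
and $K$.

\begin{definition}\label{def:current}
A \textbf{current system} with parameter $\lambda\ge1$ consists of a unital
$*$-subalgebra $\fM$ of a $C^*$-algebra, a state $\ev{\,\cdot\,}$, derivations
$\delta_f$ of $\fM$ which depend linearly on a test function $f$, and
\textbf{vertices} $I(v_1,\dots,v_n)\in\fM$ of order $1\le n\le4$ which depend
multilinearly on test forms. We require:
\begin{enumerate}
\item[(C1)] $\displaystyle\|I(v_1,\dots,v_n)\|\le\lambda^n
\sum_{z_1,\dots,z_n\in\Gamma}e^{-\diam\{z_1,\dots,z_n\}/\lambda}\prod_i|v_i|_{z_i}$.

\item[(C2)] $I(v)$ and $W(u,v):=I(u)I(v)+I(u,v)$ are self-adjoint.

\item[(C3)] For $n\le3$,
\[
\delta_fI(v_1,\dots,v_n)=\sum_{i=1}^nI(v_1,\dots,[f,v_i],\dots,v_n)
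-I(d_Af,v_1,\dots,v_n)\,.
\]

\item[(C4)] $|\ev{I(d_Af)O}-\ev{\delta_fO}|\le e^{-\sqrt L}\|f\|_\infty\|O\|$ for
all $O\in\fM$.
\end{enumerate}
\end{definition}

Here $\ev{I(v)}$ and $\ev{W(v,v)}$ play the role of the first and second derivatives
of the partition function in the direction $v$. Property (C3) expresses gauge
covariance, and (C4) is an approximate Ward identity.

\begin{theorem}\label{thm:block}
If $N\ge C\lambda^8$, then every current system satisfies
\[
|\ev{I(b)}|\le C\lambda^8/N
\]
for all $(K,2)$-regular forms $b$ supported in $\square_1$.
\end{theorem}

The proof occupies the rest of this section. We first record that (C1) and (C2) give
\begin{equation}\label{eq:two}
\|I(u,v)\|\le C\lambda^4\Big(\sum_z|u|_z^2\Big)^{1/2}\Big(\sum_z|v|_z^2\Big)^{1/2},
\qquad [I(u),I(v)]=I(u,v)^*-I(u,v)\,.
\end{equation}

\begin{remark}\label{rmk:errors}
Call a test form \textbf{short} if it is bounded by $C$ and its support has diameter
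at most $2^{CN^{3/2}}$. Call a test function short if the same holds for the function
and for its differential. By (C1), a product of at most $CN$ vertices with short
arguments has norm at most $2^{CN^{5/2}}$. In the expectation of such a product we
shall perform three operations:
\begin{enumerate}[(a)]
\item use (C4) as an equality;
\item discard a term which contains a vertex with two arguments whose supports are at
distance at least $D$;
\item replace $d_Af$ by $df$, or conversely, for a short $f$.
\end{enumerate}
The resulting errors are at most $2^{CN^{5/2}}$ times $e^{-\sqrt L}$,
$e^{-D/2\lambda}$ and $L^{-1}$, respectively. For large $N$ a polynomial number of
such operations therefore costs at most $L^{-1/2}$. We write $\approx$ for equality
up to this error. If only (a) and (b) are used, the cost is at most $L^{-10}$.
\end{remark}

\subsection{Local estimates}

In this subsection all given functions and forms are supported within distance $D^3$
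of $\square_2$, so that the cutoffs introduced below are supported in $\square_3$.
From (C3), (C4) and the Leibniz rule we obtain
\begin{align}
\ev{W(d_Af,u)O}&\approx\ev{I([f,u])O}+\ev{I(u)\delta_fO}\,,\label{eq:ward1}\\
\ev{W(d_Af,d_Ag)O}&\approx\ev{I([f,d_Ag])O}+\ev{\delta_g\delta_fO}\,.\label{eq:ward2}
\end{align}
In the rest of this section $g$, like $f$, denotes a test function. Our task is to
estimate the multilinear expression
\begin{equation}\label{eq:R}
\cR(f,g;f',g'):=\big\langle W(d_Af,d_Ag)\,W(d_Af',d_Ag')\big\rangle
-\big\langle W\big([f,d_Ag],[f',d_Ag']\big)\big\rangle\,.
\end{equation}

\begin{lemma}\label{lem:local}
Let $f,g,f',g'$ be short, and let $S'$ contain the supports of $f'$ and $g'$. If $f$
or $g$ is supported at distance at least $D$ from $S'$, then
$|\cR(f,g;f',g')|\le L^{-10}$.
\end{lemma}

\begin{proof}
Put $w:=[f,d_Ag]$, $w':=[f',d_Ag']$ and $W':=W(d_Af',d_Ag')$. Apply \eqref{eq:ward2}
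to $(f,g)$ with $O=W'$, and to $(f',g')$ with $O=I(w)$. Since
$\ev{I(w)W'}=\overline{\ev{W'I(w)}}$ by (C2), we find
\[
\cR(f,g;f',g')\approx\ev{\delta_g\delta_fW'}
+\overline{\ev{\delta_{g'}\delta_{f'}I(w)}}-\ev{I(w,w')}\,.
\]
Expand the right-hand side by (C3). Every vertex which occurs has an argument
supported in $S'$. Every term contains an argument supported in
$\operatorname{supp}f$ and an argument supported in $\operatorname{supp}g$. Thus each
term vanishes or can be discarded by (b). Operation (c) was not used.
\end{proof}

The next lemma is a quantitative Mermin--Wagner bound. It uses rotations about one
axis at a time.

\begin{lemma}\label{lem:MW}
Let $S$ have diameter at most $D^3$. Let $O$ be a product of at most three vertices
of order at most two, whose arguments are bounded by $C$ and supported in $S$. Let
$e=\chi T_a$ be short, with $\chi$ constant on the $D$-neighbourhood of $S$. Then
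\[
|\ev{I(de)O}|\le CD^{-2}\,.
\]
Moreover, $|\ev{I(w)}|\le CD^{-2}$ for every form $w$ bounded by $C$ and supported in
$S$.
\end{lemma}

\begin{proof}
Let $\rho_aO$ be the sum of the products obtained by applying $\ad T_a$ to one
argument of $O$ at a time. By (C3) and (C4),
$\ev{I(de)O}\approx\chi|_S\,\ev{\rho_aO}$. Also, for $w=\sum_aw^aT_a$ we have
$I(w)=\sum_a\rho_{a+1}I(w^aT_{a+2})$. It is therefore enough to bound
$\ev{\rho_aO}$. Extend the vertices complex multilinearly and decompose each argument
into eigenvectors of $\ad T_a$. This reduces the problem to bounding $\ev{O}$ when
$\rho_aO=imO$ for an integer $m\ne0$.

Let $n:=\lceil CN\rceil$ be so large that $2^{-n}\|O\|\le D^{-2}$. Choose
$e_i=\chi_iT_a$, $1\le i\le n$, where each $\chi_i$ equals $1$ on the
$D$-neighbourhood of $S$, and the $d\chi_i$ are supported in concentric annuli at
mutual distance at least $D$. A logarithmic cutoff on an annulus with ratio of radii
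$e^t$ has $\sum_z|d\chi_i|_z^2\le C/t$. Taking $t=C\lambda^4$, we get
$\|I(de_i,de_i)\|\le\frac14$ from \eqref{eq:two}. The $e_i$ are short because
$\lambda^4n\le CN^{3/2}$.

Put $Z_i:=I(de_i)$ and $F_k:=Z_k\cdots Z_1$. We have $[e_i,de_k]=0$ for all $i,k$.
Hence, for $i\ne k$, both $\delta_{e_i}Z_k$ and $[Z_i,Z_k]$ can be discarded. It
follows that
\[
\ev{F_k^*F_k}\approx\ev{Z_kF_{k-1}^*Z_kF_{k-1}}
\approx-\ev{F_{k-1}^*I(de_k,de_k)F_{k-1}}\,,
\]
and so $\ev{F_n^*F_n}\le4^{-n}+CL^{-1/2}$. On the other hand, $n$ applications of
(C4) give $\ev{F_n^*O}\approx(im)^n\ev{O}$. The Cauchy--Schwarz inequality yields
$|\ev O|\le CD^{-2}$.
\end{proof}

An \textbf{$\ell$-pair} consists of two functions of the form $\phi T_a$, with
possibly different $\phi$ and $a$, supported in a common square of side $C\ell$ and
such that $\phi$ is real and $|\phi|+\ell|d\phi|\le C$.

\begin{lemma}\label{lem:scales}
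Let $D\le\ell'\le\ell\le D^2$. If $(f,g)$ is an $\ell$-pair and $(f',g')$ is an
$\ell'$-pair, then
\[
|\cR(f,g;f',g')|\le C\lambda^8(\ell'/\ell)^2\,.
\]
\end{lemma}

\begin{proof}
By (c) we may replace $d_A$ by $d$ throughout.

\emph{Equal scales.} Consider forms bounded by $C/\ell$ and supported in a square of
side $C\ell$. By (C1), a vertex with such arguments has norm at most $C\lambda^4$ if
its order is two, and at most $C\lambda^7/\ell\le C$ if its order is three. The
first bound is independent of $\ell$ because the dimension is two.

Let $Z:=I(df)$ and $Z':=I(dg)$. Since $[f,df]=0$, we have, with $B:=I(df,df)$,
\[
\ev{Z^2}\approx-\ev B\,,\qquad\ev{Z^4}\approx-\ev{BZ^2+ZBZ+Z^2B}\,.
\]
Thus $\ev{Z^2}\le C\lambda^4$ and $\ev{Z^4}\le C\lambda^4\ev{Z^4}^{1/2}+C\lambda^8$,
so that $\ev{Z^4}\le C\lambda^8$. The same bounds hold for $Z'$. With $W:=W(df,dg)$
and $B':=I(df,dg)$,
\[
W^2=Z^2Z'^2+Z[Z',Z]Z'+WB'+B'W-B'^2\,.
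\]
By \eqref{eq:two} this gives $\ev{W^2}\le C\lambda^8+C\lambda^4\ev{W^2}^{1/2}$, hence
$\ev{W^2}\le C\lambda^8$.

Next, let $w:=[f,dg]$. By \eqref{eq:ward2},
\[
\ev{I(w)^2}\approx\ev{WI(w)}-\ev{\delta_g\delta_fI(w)}\,.
\]
By (C3), $\delta_g\delta_fI(w)$ is the sum of $I([g,[f,w]])$, whose expectation is
bounded by Lemma \ref{lem:MW}, and of four vertices of order two or three. Therefore
$\ev{I(w)^2}\le C\lambda^4\ev{I(w)^2}^{1/2}+C\lambda^4$, and
$\ev{I(w)^2}\le C\lambda^8$. For $\ell=\ell'$ the lemma now follows from
\eqref{eq:R} and the Cauchy--Schwarz inequality.

\emph{Different scales.} Let $S,S'$ be the squares of the two pairs. Note that
$D^{-2}\le(\ell'/\ell)^2$. By Lemma \ref{lem:local} we may assume
$\dist(S,S')\le D$. We keep $f',g'$ fixed, omit them from $\cR$, and put
$W':=W(df',dg')$, $w':=[f',dg']$.

Let $z$ be the centre of $S'$. Choose cutoffs $\chi_1,\chi_2$ on the scale $\ell$,
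such that $\chi_1=1$ on the $D$-neighbourhood of $S\cup S'$ and $\chi_2=1$ on the
$D$-neighbourhood of $\operatorname{supp}\chi_1$. Set
\[
e_1:=\chi_1f(z)\,,\quad e_2:=\chi_2g(z)\,,\quad
\tilde f:=f-e_1\,,\quad\tilde g:=g-e_2\,,
\]
so that $\cR(f,g)=\cR(e_1,g)+\cR(\tilde f,e_2)+\cR(\tilde f,\tilde g)$.

In the first term, $[e_1,dg]=d\hat g$ with $\hat g:=[f(z),g]$. Using (b) and
\eqref{eq:ward1} with $O=1$, we get
\[
\cR(e_1,g)\approx\ev{I(de_1)I(dg)W'}-\ev{I([\hat g,w'])}\,.
\]
In the second term $[\tilde f,de_2]=0$, so (b) and \eqref{eq:two} give
\[
\cR(\tilde f,e_2)\approx\ev{I(de_2)I(d\tilde f)W'}\,.
\]
By Lemma \ref{lem:MW}, both terms are $O(D^{-2})$.

For the third term, let $\chi'$ be a cutoff on the scale $\ell'$ which equals $1$ on
the $D$-neighbourhood of $S'$. Lemma \ref{lem:local} gives
$\cR(\tilde f,\tilde g)\approx\cR(\chi'\tilde f,\chi'\tilde g)$. The functions
$\tilde f,\tilde g$ vanish at $z$ and have gradients bounded by $C/\ell$. Hence
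$(\ell/\ell')\chi'\tilde f$ and $(\ell/\ell')\chi'\tilde g$ form an $\ell'$-pair, and
the case of equal scales concludes the proof.
\end{proof}

\subsection{From the second response to the first}

\begin{proposition}\label{prop:convex}
If $N\ge C\lambda^8$, then $\ev{W(v,v)}\ge-C\lambda^8/N$ for all $(K,1)$-regular forms
$v$ supported in $\square_2$.
\end{proposition}

\begin{proof}
Fix $\psi\in C_c^\infty((-2,2)^2)$ with
\begin{equation}\label{eq:psi}
\sum_{y\in\ZZ^2}\psi(x-y)=1\,,\qquad\sum_{y\in\ZZ^2}(x-y)\psi(x-y)=0\,.
\end{equation}
For instance, convolve $(1-|x_1|)_+(1-|x_2|)_+$ with an even mollifier. Fix also
$\tilde\psi\in C_c^\infty((-3,3)^2)$ equal to $1$ on $[-2,2]^2$. Write
$v=\sum_{a,\mu}v_\mu^aT_a\,dx_\mu$. For $\ell\in[D,D^2]$ and $k=(y,a,\mu)$, define the
$\ell$-pair
\[
f_k^\ell(x):=Lv_\mu^a(x)\,\psi(x/\ell-y)\,T_{a+1}\,,\qquad
g_k^\ell(x):=(x_\mu/\ell-y_\mu)\,\tilde\psi(x/\ell-y)\,T_{a+2}\,.
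\]
We keep only the indices with $f_k^\ell\ne0$; there are at most $C(L/\ell)^2$ of them.
The first identity in \eqref{eq:psi} gives $\sum_k[f_k^\ell,dg_k^\ell]=(L/\ell)v$, and
the second gives $\sum_k[f_k^\ell,[A,g_k^\ell]]=0$. Thus, for every $\ell$,
\[
v=\frac\ell L\sum_k[f_k^\ell,d_Ag_k^\ell]\,.
\]
Consider the self-adjoint elements
$W_\ell:=\frac\ell L\sum_kW(d_Af_k^\ell,d_Ag_k^\ell)$. By multilinearity,
\[
\ev{W_\ell W_{\ell'}}-\ev{W(v,v)}=\frac{\ell\ell'}{L^2}\sum_{k,k'}
\cR\big(f_k^\ell,g_k^\ell;f_{k'}^{\ell'},g_{k'}^{\ell'}\big)\,.
\]
Let $\ell'\le\ell$. For each $k'$, Lemma \ref{lem:local} applies to all but $C$
indices $k$, and Lemma \ref{lem:scales} applies to the remaining ones. Therefore
\[
\big|\ev{W_\ell W_{\ell'}}-\ev{W(v,v)}\big|
\le C\,\frac{\ell\ell'}{L^2}\Big(\frac L{\ell'}\Big)^2\lambda^8
\Big(\frac{\ell'}\ell\Big)^2=C\lambda^8\,\frac{\ell'}\ell\,.
\]
By complex conjugation the same bound holds for $\ev{W_{\ell'}W_\ell}$. Averaging over
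the scales $\ell=2^n$, $N\le n<2N$, we conclude that
\[
0\le\Big\langle\Big(\frac1N\sum_nW_{2^n}\Big)^2\Big\rangle
\le\ev{W(v,v)}+\frac{C\lambda^8}{N^2}\sum_{n,n'}2^{-|n-n'|}
\le\ev{W(v,v)}+\frac{C\lambda^8}N\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:block}]
We claim that there are $36$ test functions $\phi_i$, supported in $\square_2$, such
that each $d_A\phi_i$ is $(C,1)$-regular and
\begin{equation}\label{eq:squares}
b=\sum_i[\phi_i,d_A\phi_i]\,.
\end{equation}
By (C3) and (C4), $\ev{I([\phi_i,d_A\phi_i])}$ differs from
$\ev{W(d_A\phi_i,d_A\phi_i)}$ by at most $C\lambda Le^{-\sqrt L}$. Given the claim,
Proposition \ref{prop:convex}, applied with a larger $K$, therefore yields
$\ev{I(b)}\ge-C\lambda^8/N$. The same bound for $-b$ proves the theorem.

To prove the claim, let $\chi$ be a cutoff on the scale $L$ which equals $1$ on
$\square_1$ and is supported in $\square_2$. Put $\Theta:=b/2-A$, and fix $K'$,
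depending only on $K$, with $K'\ge12L\sup|\Theta^c_\mu|$ for all $c,\mu$. For each of
the twelve indices $n=(\pm,c,\mu)$ set
\[
\theta_n:=\pm\frac{K'x_\mu}L\,T_c\,,\qquad
p_n:=\Big(\frac1{12}\pm\frac{L\Theta_\mu^c}{2K'}\Big)^{1/2}.
\]
Then $p_n^2\ge\frac1{24}$, $\sum_np_n^2=1$ and $\sum_np_n^2\,d\theta_n=\Theta$. Let
$e_{n,a}:=\Ad_{\exp\theta_n}T_a$ and $\phi_{n,a}:=\chi p_ne_{n,a}$. Since
$de_{n,a}=[d\theta_n,e_{n,a}]$, we have
\[
[\phi_{n,a},d_A\phi_{n,a}]=\chi^2p_n^2\,\big[e_{n,a},[d\theta_n+A,e_{n,a}]\big]\,.
\]
Every orthonormal basis $(e_a)$ of $\mathfrak{g}$ satisfies
$\sum_a[e_a,[T,e_a]]=2T$ for all $T\in\mathfrak{g}$. The sum over $n$ and $a$ is
therefore $2\chi^2(\Theta+A)=b$, which is \eqref{eq:squares}. The regularity of
$d_A\phi_{n,a}$ follows from that of $A$ and $b$.
\end{proof}

\section{The joint response of many blocks}
\label{sec:many}

We now return to the equilibrium state $\omega$ and show that the estimate of Theorem
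\ref{thm:block} multiplies over disjoint blocks. We keep the notation $L=2^{N^3}$.

\begin{theorem}\label{thm:many}
Let $N\ge C\kappa^8$. Let $c_1,\dots,c_k\in\Gamma$ be such that the blocks
$c_i+\square_5$ are disjoint and $\Phi_z$ is invariant for all $z$ in these blocks. Let
$A,b_1,\dots,b_k$ be $(K,2)$-regular forms, with $b_i$ supported in $c_i+\square_1$.
Then, for every local $O$ supported outside the blocks,
\[
|\partial_{b_1}\cdots\partial_{b_k}\omega_A(O)|\le\varepsilon^k\,\|O\|\,\omega_A(1)\,,
\qquad\varepsilon:=C\kappa^8/N\,.
\]
\end{theorem}

When we discuss a single block we place its centre at the origin. Note that no
$\Phi_z(A)$ is affected by two different forms $b_i$.

\subsection{Product estimate for classical equilibrium states}

\begin{proof}[Proof of Theorem \ref{thm:many}, classical case]
Fix the spins outside $\square_4$, and let $\ev{\,\cdot\,}$ be the Gibbs distribution of
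$H(A)$ on $\fM:=C^\infty(M^{\square_4\cap\Gamma})$. Set
\[
I(v_1,\dots,v_n):=-\partial_{v_1}\cdots\partial_{v_n}H(A)\,,\qquad
\delta_f:=\frac d{dt}\alpha_{e^{tf}}\Big|_{t=0}\,.
\]
Then (C1) holds with $\lambda=C\kappa$ by \eqref{eq:deriv}, and (C2) is clear. Since
$g\cdot(A+v)=g\cdot A+\Ad_gv$, Equation \eqref{eq:cov} gives
\begin{equation}\label{eq:vertexcov}
\alpha_g\big(I_A(v_1,\dots,v_n)\big)=I_{g\cdot A}(\Ad_gv_1,\dots,\Ad_gv_n)\,,
\end{equation}
where the subscript shows the connection. Differentiation at $g=e^{tf}$ yields (C3).
Finally $\delta_fH(A)=I(d_Af)$, so the invariance of $\nu$ gives (C4) with no error.

We have $\partial_{b_1}\cdots\partial_{b_k}\omega_A(O)=\omega_A\big(O\prod_iI(b_i)\big)$.
Conditionally on the spins outside $\bigcup_i(c_i+\square_4)$, the factors $I(b_i)$ are
independent. By Theorem \ref{thm:block}, each has conditional mean of modulus at most
$\varepsilon$.
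\end{proof}

\subsection{Product estimate for quantum KMS states}

In the quantum case the conditioning is replaced by a projection onto the vectors which
satisfy the Ward identities of a block. We first construct the currents.

Let $H_\square(A):=\sum_{z\in\square_4}\Phi_z(A)$, and let $\tau_t^A$ be the dynamics it
generates. For $s\in[0,\frac12]$ define
\[
p_s(\zeta):=\frac1\zeta\Big(\frac{e^{\zeta(s-1/4)}}{\cosh(\zeta/4)}-1\Big)\,.
\]
Then $\partial_sp_s-\zeta p_s=1$ and $p_{1/2}=-p_0=\zeta^{-1}\tanh(\zeta/4)$. On the
strip $|\operatorname{Im}\zeta|\le2$ the function $p_s$ is holomorphic and bounded by
$C/(1+|\zeta|)$. By the Paley--Wiener theorem,
$p_s(\zeta)=\int k_s(t)e^{i\zeta t}dt$ with $e^{2|t|}k_s$ bounded in $L^2$. Hence
\begin{equation}\label{eq:kernel}
\sup_s\int|k_s(t)|\,e^{|t|}\,dt<\infty\,.
\end{equation}
For a test form $v$ we set
\[
P_s(v):=\int k_s(t)\,\tau_t^A\big(\partial_vH(A)\big)\,dt\,,\qquad
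E_s(v):=\big[H(A)-H_\square(A),P_s(v)\big]\,.
\]
These belong to $\fA_{\square_5}$, the element $P_{1/2}(v)=-P_0(v)$ is self-adjoint, and
\begin{equation}\label{eq:ode}
\dot P_s(v)-[H(A),P_s(v)]=\partial_vH(A)-E_s(v)\,.
\end{equation}

Let $\fM$ be the finite dimensional algebra generated by $O^\lt$ and $O^\rt$,
$O\in\fA_{\square_5}$. Let $q(f):=\frac d{dt}\prod_xU_x(e^{tf(x)})|_{t=0}$. We define
\begin{gather*}
I(v):=-2\big(P_{1/2}(v)^\lt+P_{1/2}(v)^\rt\big)\,,\\
I(v_0,v_1,\dots,v_n):=\partial_{v_0}I(v_1,\dots,v_n)
-\tfrac12\big[I(v_0),I(v_1,\dots,v_n)\big]\,,\\
a_f:=q(f)^\lt-q(f)^\rt+\tfrac12I(d_Af)\,,\qquad\delta_f:=[a_f,\cdot\,]\,.
\end{gather*}
By \eqref{eq:cov} we have $\partial_{d_Af}H(A)=-[q(f),H(A)]$. Thus $a_f$ depends only on
the values of $f$ on $\Gamma$, and $a_f=\sum_{x,c}f^c(x)a_{x,c}$. Here $x$ runs over the
sites in the interior of $\square_3$, and $a_{x,c}$ corresponds to $T_c$ times a fixed
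bump function which equals $1$ at $x$ and vanishes at all other sites. Let $\Pi\in\fM$ be
the spectral projection of $\sum_{x,c}a_{x,c}^*a_{x,c}$ for the interval
$[0,e^{-4\sqrt L}]$.

\begin{lemma}\label{lem:quantum}
For every unit vector in the range of $\Pi$, these data and the corresponding vector
state form a current system with $\lambda=C\kappa$. Moreover,
$\|E_s(v)\|\le e^{-L^{3/4}}\|v\|_\infty$.
\end{lemma}

\begin{proof}
Property (C2) holds because
$W(u,v)=\frac12\big(I(u)I(v)+I(v)I(u)\big)+\partial_uI(v)$.

By \eqref{eq:cov} and induction on $n$, Equation \eqref{eq:vertexcov} holds, where
$\alpha_g$ now acts on both the left and the right copy of $\fA_{\square_5}$. This action
is generated by $[q(f)^\lt-q(f)^\rt,\cdot\,]$. Differentiating and adding the commutator
with $\frac12I(d_Af)$, we obtain (C3).

Since $a_f+a_f^*=I(d_Af)$, we have
\[
\ev{I(d_Af)O}-\ev{\delta_fO}=\ev{a_f^*O}+\ev{Oa_f}\,.
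\]
As $\|a_f\Pi\|\le CL\,e^{-2\sqrt L}\|f\|_\infty$, this proves (C4).

For (C1) we use the Lieb--Robinson bound \cite{LR,NOS}, whose proof needs only the
commutativity of disjointly localized observables. It states that, for $O\in\fA_{B_z}$ and
$\rho\ge r$, the operator $\tau_t^A(O)$ lies within $C\|O\|e^{C\kappa|t|-\rho}$ of an
operator of the same norm localized within distance $\rho$ of $z$. We also use Duhamel's
formula
\[
\partial_v\big(\tau_t^A(O)\big)=\tau_t^A(\partial_vO)
+i\int_0^t\big[\tau_{t'}^A(\partial_vH(A)),\tau_t^A(O)\big]\,dt'\,.
\]
Left and right copies commute. Hence $I(v_1,\dots,v_n)$ is a linear combination of
boundedly many terms, each the left or right copy of an integrated iterated commutator.
The entries of the commutator are time evolved derivatives of terms $\Phi_z(A)$, summed
over their sites, and each $\partial_{v_i}$ occurs in exactly one entry. The integration
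is over at most $n$ times $t_i$ with weights $k_{1/2}(t_i)$, and over at most $n-1$
further times in $[-T,T]$, where $T:=\max|t_i|$.

Suppose the sites of the entries form a set of diameter $d>7r$. As there are at most four
of them, they split into two nonempty groups at distance at least $d/3$. The commutator
vanishes once each entry is replaced by its approximation of radius $d/7$. By
\eqref{eq:deriv}, its norm is therefore bounded, for any $d$, by
\[
C\kappa^n\min\{1,e^{C\kappa T-d/7}\}\prod_i|v_i|_{z_i}
\le C\kappa^ne^{T/2-d/(C'\kappa)}\prod_i|v_i|_{z_i}\,,
\]
where $z_i$ is the site of the entry containing $\partial_{v_i}$. Here we used
$\min\{1,x\}\le x^{1/(2C\kappa)}$. The time integrals converge by \eqref{eq:kernel}, which
gives (C1).

Finally, $E_s(v)$ is a sum of at most $CL^3$ integrated commutators whose two sites are at
distance at least $L-r$. The same estimate gives
$\|E_s(v)\|\le C\kappa^2L^3e^{-L/(C'\kappa)}\|v\|_\infty$, which implies the last claim.
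\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}, quantum case]
Let $I_i:=I(b_i)$ and $\Pi_i$ be the operators constructed in the $i$-th block, and
$\Pi_i^\perp:=1-\Pi_i$. Operators of different blocks commute with each other and with
$O$. Lemma \ref{lem:quantum} and Theorem \ref{thm:block} give
\begin{equation}\label{eq:compress}
\|\Pi_iI_i\Pi_i\|\le C\kappa^8/N\,,\qquad\|I_i\|\le C\kappa L\,.
\end{equation}

Consider the vectors $\Xi$ of Remark \ref{rmk:araki} built on $\Omega_A$. We apply
\eqref{eq:path} first to the path $P_s(v)$, using \eqref{eq:ode}, and then to the constant
path $q(f)$. In the presence of arbitrary insertions in the other blocks, we obtain
\begin{align}
-\int_0^{1/2}\Xi(\partial_vH(A),s;\cdots)\,ds
&=\tfrac12I(v)\,\Xi(\cdots)-\int_0^{1/2}\Xi(E_s(v),s;\cdots)\,ds\,,\label{eq:ins1}\\
a_f\,\Xi(\cdots)&=\int_0^{1/2}\Xi(E_s(d_Af),s;\cdots)\,ds\,.\label{eq:ins2}
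\end{align}
For $S\subset\{1,\dots,k\}$, let $\Xi_S$ be the vector with insertions
$(E_{s_i}(b_i),s_i)$, $i\in S$, integrated over $[0,\frac12]^S$. We claim that, for
disjoint $S$ and $S'$,
\begin{equation}\label{eq:tail}
\Big\|\prod_{i\in S'}\Pi_i^\perp\,\Xi_S\Big\|\le L^{-3|S|-3|S'|}\|\Omega_A\|\,.
\end{equation}
Indeed, in each block $\Pi_i^\perp\le e^{4\sqrt L}\sum_{x,c}a_{x,c}^*a_{x,c}$. These
inequalities may be multiplied, because the blocks commute. So the square of the left-hand
side of \eqref{eq:tail} is at most $e^{4|S'|\sqrt L}$ times a sum of at most
$(CL^2)^{|S'|}$ terms $\|\prod_{i\in S'}a_{x_i,c_i}\Xi_S\|^2$. By \eqref{eq:ins2}, each of
these vectors has one insertion $E_s$ in every block of $S\cup S'$. By Remark
\ref{rmk:araki}(i) and Lemma \ref{lem:quantum}, its norm is at most
$(Ce^{-L^{3/4}})^{|S|+|S'|}\|\Omega_A\|$. This proves \eqref{eq:tail}.

By Remark \ref{rmk:araki}(ii), the mixed derivative of $\Omega_A$ along the $b_i$,
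$i\in S$, is the vector with insertions $(-\partial_{b_i}H(A),s_i)$, integrated over
$[0,\frac12]^S$. We apply \eqref{eq:ins1} in each block and use the Leibniz rule for
$\omega_A(O)=(\Omega_A,O\Omega_A)$. A factor $\frac12I_i$ can come from either side of the
scalar product, so that
\[
\partial_{b_1}\cdots\partial_{b_k}\omega_A(O)
=\sum_{S_0\sqcup S_1\sqcup S_2=\{1,\dots,k\}}(-1)^{|S_1|+|S_2|}
\Big(\Xi_{S_1},\,O\prod_{i\in S_0}I_i\;\Xi_{S_2}\Big)\,.
\]
Insert $I_i=\Pi_iI_i\Pi_i+\Pi_i^\perp I_i\Pi_i+I_i\Pi_i^\perp$. Let $\Pi_i^\perp$ act on
$\Xi_{S_1}$ in the second summand and on $\Xi_{S_2}$ in the third. By \eqref{eq:compress}
and \eqref{eq:tail}, the total is bounded by
\[
\big(C\kappa^8/N+2C\kappa L^{-2}+2L^{-3}\big)^k\,\|O\|\,\|\Omega_A\|^2\,.
\]
Since $\|\Omega_A\|^2=\omega_A(1)$, the proof is complete.
\end{proof}

\section{Common exponential decay at all temperatures}
\label{sec:decay}

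We now deduce Theorem \ref{thm:main} from \eqref{eq:statecov} and Theorem \ref{thm:many}.
The argument is the same for classical and quantum systems. We introduce a $\ZZ_4$ gauge
field on the coarse lattice $L\ZZ^2$ and expand around its uniform average. On the nodes,
edges and closed plaquettes of this lattice we use the following notation. Edges are
oriented in the positive coordinate directions, and $d\phi(e):=\phi(e_+)-\phi(e_-)$ for a
function $\phi$ on the nodes.

\begin{lemma}\label{lem:coarse}
There is an absolute constant $K$ with the following property. To every finitely supported
$\ZZ_4$-valued function $u$ on the edges one can assign a $(K/2,2)$-regular connection
$A[u]$ such that:
\begin{enumerate}[(i)]
\item on a plaquette, $A[u]$ depends only on the values of $u$ on its four edges, and
vanishes if these vanish;
\item for every finitely supported $\ZZ_4$-valued $\phi$ there is a smooth $g$ with
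$A[u+d\phi]=g\cdot A[u]$. It equals $1$ on the plaquettes where $\phi\equiv0$, and it
equals $h$ on the plaquettes where $\phi\equiv1$ and $u\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling we may take $L=1$. Let $\vartheta$ be smooth, with $\vartheta(t)=0$ for
$t\le\frac13$ and $\vartheta(t)=1$ for $t\ge\frac23$. Let $\tilde u_e\in\{0,1,2,3\}$
represent $u_e$, and put $u':=u+d\phi$. In a thin neighbourhood of the edge $e$ which
starts at $y$ in the direction $\mu$, set
\[
A[u]:=-\pi\tilde u_eT_3\,d\vartheta(x_\mu-y_\mu)\,,\qquad
g_{u,\phi}:=h^{\phi(y)}
\exp\big(\pi(\tilde u'_e-\tilde u_e)\,\vartheta(x_\mu-y_\mu)\,T_3\big)\,.
\]
Near every node $y$ these equal $0$ and $h^{\phi(y)}$, so they are smooth on a
neighbourhood of the grid. There $g_{u,\phi}\cdot A[u]=A[u']$ and
$g_{u',\phi'}\,g_{u,\phi}=g_{u,\phi+\phi'}$.

On the boundary of a plaquette $p$, write uniquely $u=u^0+d\psi$, where $u^0$ is supported
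on the bottom edge and $\psi$ vanishes at the lower left corner. Extend $A[u^0]$ from a
neighbourhood of $\partial p$ to a smooth $\RR T_3$-valued form $A^0$ on $p$, depending
only on $u^0$. Since $SU(2)$ is simply connected, $g_{u^0,\psi}$ extends from a
neighbourhood of $\partial p$ to a smooth map $\gamma_u\colon p\to SU(2)$. We take $A^0=0$
if $u^0=0$, and $\gamma_u=1$ if $u=0$. Define $A[u]:=\gamma_u\cdot A^0$ on $p$. Making the
same finitely many choices in all plaquettes gives (i) and the regularity.

For (ii), let $c$ be the value of $\phi$ at the lower left corner of $p$. Then
$u'=u^0+d(\psi+\phi-c)$. The constant $h^c$ fixes $A^0$, so
$g:=\gamma_{u'}h^c\gamma_u^{-1}$ maps $A[u]$ to $A[u']$ on $p$. Near $\partial p$ it equals
$g_{u,\phi}$, hence these maps fit together smoothly. The stated values of $g$ follow from
the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
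Take $K$ from Lemma \ref{lem:coarse}. Choose $N=\lceil C\kappa^8\rceil$ with $C$ so large
that Theorem \ref{thm:many} applies with $\varepsilon\le1$ and
\[
\theta:=2e^7\varepsilon^{1/1000}\le(16e)^{-1}\,.
\]
Then $L=2^{N^3}\le\exp(C\kappa^{24})$, and it suffices to prove \eqref{eq:main} with
$\xi=L$. We may assume $R\ge100L$. Since $h^4=1$, the observable $O$ is a sum of at most
four eigenvectors of $\alpha_h^X$ in $\fA_{X\cup Y}$, each of norm at most $\|O\|$. It is
therefore enough to bound $|\omega(O)|$ when $\|O\|\le1$ and $\alpha_h^XO=\zeta O$ with
$\zeta\ne1$.

Call a node $y$ \emph{inner} if $\dist(y,X)\le10L$, and \emph{outer} if
$\dist(y,X)\ge R-10L$. Let $\cE$ be the finite set of edges with an endpoint that is
neither inner nor outer. For $e\in\cE$ the block $e_-+\square_5$ misses $X\cup Y$, and
$\Phi_z$ is invariant for all $z$ in it. For $u\in\ZZ_4^{\cE}$, extended by zero, put
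\[
F(u):=\omega_{A[u]}(O)\,,\qquad\text{so that}\quad F(0)=\omega(O)\,.
\]
Suppose that $\phi=1$ on the inner nodes and $\phi=0$ on the outer nodes. Then $d\phi$ is
supported in $\cE$. The map $g$ of Lemma \ref{lem:coarse} is admissible, equals $h$ on $X$
and equals $1$ on $Y$. Thus \eqref{eq:statecov} gives
\begin{equation}\label{eq:charge}
F(u)=\zeta F(u+d\phi)\,.
\end{equation}

\emph{The expansion.} Let $\mathbb{E}_e$ be the uniform average over $u_e$. Write the
evaluation at $u_e=0$ as $\mathbb{E}_e+\mathbb{D}_e$. Then
\[
F(0)=\sum_{S\subset\cE}w(S)\,,\qquad
w(S):=\prod_{e\in S}\mathbb{D}_e\prod_{e\in\cE\setminus S}\mathbb{E}_e\;F\,.
\]
A \emph{crossing} is a connected subset of $\cE$ which touches both an inner and an outer
node. Suppose that no connected component of $S$ is a crossing. Let $\phi$ be the indicator
function of the nodes which are inner or are joined in $S$ to an inner node. Then $\phi=0$
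on the outer nodes and $d\phi=0$ on $S$. Since the averages $\mathbb{E}_e$ are shift
invariant, \eqref{eq:charge} gives $w(S)=\zeta w(S)$, so $w(S)=0$.

Inclusion-exclusion over the crossing components of $S$ now yields
\begin{equation}\label{eq:incl}
F(0)=\sum_{m\ge1}(-1)^{m+1}\sum_{\{\gamma_1,\dots,\gamma_m\}}
\hat w(\gamma_1\cup\dots\cup\gamma_m)\,.
\end{equation}
Here the $\gamma_i$ are crossings with no common nodes. For their union $\gamma$, the weight
$\hat w(\gamma)$ is the sum of $w(S)$ over all $S$ which have each $\gamma_i$ as a
component. Explicitly, it is obtained from $F$ by applying $\mathbb{D}_e$ on $\gamma$,
applying $\mathbb{E}_e$ on the at most $6|\gamma|$ other edges of $\cE$ which touch
$\gamma$, and setting $u_e=0$ on all remaining edges.

\emph{The weights.} We claim that $|\hat w(\gamma)|\le\theta^{|\gamma|}$. The block of an
edge meets the blocks of at most $2\cdot21^2<1000$ edges. So we can select
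$e_1,\dots,e_k\in\gamma$, $k\ge|\gamma|/1000$, with disjoint blocks. Fix the variables on
all other edges, and let $u$ be the resulting configuration with $u_{e_i}=0$ for all $i$.
By Lemma \ref{lem:coarse}(i), a change of $u_{e_i}$ adds to $A[u]$ a $(K,2)$-regular form
$b_i$ supported in the two plaquettes adjacent to $e_i$. Hence
$\prod_i\mathbb{D}_{e_i}F$ is an average of expressions
\[
(-1)^k\int_{[0,1]^k}\partial_{b_1}\cdots\partial_{b_k}\omega_{A_t}(O)\,dt\,,
\qquad A_t:=A[u]+\sum_it_ib_i\,.
\]
By Theorem \ref{thm:many}, the integrand is bounded by $\varepsilon^k\omega_{A_t}(1)$.

To bound $\omega_{A_t}(1)$, we go from $0$ to $A_t$ by switching on one edge at a time
along a straight segment, the selected edges last. This takes at most $7|\gamma|$ steps. On
each plaquette, every intermediate connection is a convex combination of two connections
from Lemma \ref{lem:coarse}, so it is $(K,2)$-regular. By Theorem \ref{thm:many} with one
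block and $O=1$, each step changes the logarithm of the total mass by at most
$\varepsilon\le1$. Thus $\omega_{A_t}(1)\le e^{7|\gamma|}$. Each of the remaining
$\mathbb{D}_e$ costs at most a factor $2$, and the claim follows.

\emph{Summation.} There are at most $21^2|X|$ inner nodes. At most $16^n$ connected sets of
$n$ edges touch a given node, since such a set is traced by a walk of $2n$ steps. A crossing
has at least $R/L-20$ edges. Therefore
\[
\Sigma:=\sum_{\gamma\text{ crossing}}\theta^{|\gamma|}
\le21^2|X|\sum_{n\ge R/L-20}e^{-n}\le C|X|\,e^{-R/L}\,.
\]
Equation \eqref{eq:incl} gives $|\omega(O)|\le e^\Sigma-1$. Since also $|\omega(O)|\le1$, we
conclude that $|\omega(O)|\le2\Sigma\le C|X|e^{-R/L}$.
\end{proof}

\end{document}
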